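\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}

\title[Hardy-Sobolev equations on convex domains]{The Exact Solvability Threshold for Sobolev and Hardy-Sobolev Equations on Convex Domains of $\R^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
Let $\Omega$ be a bounded convex domain of $\R^3$ and let $\mu\geq 0$. We prove that the Brezis-Nirenberg problem $-\Delta u=u^5+\mu u^3$ has a positive solution in $H_0^1(\Omega)$ if and only if $\mu>8/(\sqrt3\,\pi\, r(\Omega))$, where $r(\Omega)$ is the maximal harmonic radius. More generally, for
$$-\Delta u-\lambda u=\frac{u^{5-2s}+\mu u^{3-2s}}{|x-x_0|^s},$$
with $s\in[0,1)$, $\lambda\leq\lambda_1(\Omega-\Omega)$ and $x_0$ the point of largest mass, we show that the sufficient condition on the mass given by test-functions is also necessary. No symmetry of the domain and no bound on the energy are assumed. The proof rests on a sharp inequality for supersolutions of Hardy-Sobolev equations, valid on compact manifolds of any dimension $n\geq3$.
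\end{abstract}
\maketitle

Let $\Omega$ be a bounded convex domain of $\R^3$, and let $\lambda_1=\lambda_1(\Omega)$ be the first Dirichlet eigenvalue of $-\Delta:=-\sum\partial_i^2$. Given $s\in[0,1)$, $x_0\in\Omega$, $\lambda<\lambda_1$ and $\mu\geq0$, we look for weak solutions $u\in H_0^1(\Omega)$ of
\begin{equation}\label{eq}
-\Delta u-\lambda u=\frac{u^{q-1}+\mu u^{q-3}}{|x-x_0|^s},\qquad u>0\ \hbox{ in }\Omega,
\end{equation}
where $q:=6-2s$ is the critical Hardy-Sobolev exponent. For $s=0$ the right-hand side is $u^5+\mu u^3$. We write the Dirichlet Green's function of $L:=-\Delta-\lambda$ as
$$G_x(y)=G(x,y)=\frac1{4\pi|x-y|}-H(x,y).$$
The Robin function is $R(x):=H(x,x)$, and $-R(x)$ is the mass at $x$. The exponent $q-3$ is the borderline one for which the perturbation and the mass contribute at the same order to the energy of a concentrated function.

\medskip\noindent In dimension three, existence theorems for critical equations go through a global condition on the mass. This goes back to Schoen \cite{Sch}; see Brezis \cite{Br} for domains. For Hardy-Sobolev equations, Jaber \cite{J1} obtained a solution when the mass is positive at the singular point, and he treated subcritical perturbations in \cite{J2}. Such conditions come from test-functions, and the basic question is whether there can be a solution when they fail. For $s=\mu=0$, Druet \cite{Dr} proved that there is then no \emph{minimizing} solution.

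\medskip\noindent For arbitrary positive solutions, exact answers were, to our knowledge, limited to balls. Brezis and Nirenberg \cite{BN} proved that for $s=\mu=0$ the problem in a ball is solvable exactly when $\lambda_1/4<\lambda<\lambda_1$, and Atkinson and Peletier \cite{AP} studied superlinear perturbations in a ball by ODE methods. For $s=\lambda=0$ and a strictly star-shaped domain, it is shown in \cite{BN} that there is a solution for large $\mu$ and none for small $\mu$, with a gap between the two ranges. See Druet-Laurain \cite{DL} for related perturbative nonexistence results.

\medskip\noindent We close this gap on every convex domain. We set
$$m:=2-s,\qquad c_s:=\frac{4m^3\sin(\pi/m)}{(m+1)^{1-1/m}},\qquad \lambda_0:=\lambda_1(\Omega-\Omega),$$
where $\Omega-\Omega=\{x-y\,;\,x,y\in\Omega\}$. The Brunn-Minkowski inequality for the first eigenvalue \cite{BL} gives $0<\lambda_0\leq\lambda_1/4$, with equality when $\Omega$ is centrally symmetric.

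\begin{theorem}\label{th1}
Let $\Omega\subset\R^3$ be a bounded convex domain, $s\in[0,1)$, $\mu\geq0$ and $\lambda\in(-\infty,\lambda_0]$. Then $R$ has a unique minimum point. Taking this point as $x_0$, which is no restriction when $s=0$, problem \eqref{eq} has a solution if and only if
\begin{equation}\label{cond}
\mu>c_s\,R(x_0).
\end{equation}
In particular, $-\Delta u=u^5+\mu u^3$ has a positive solution in $H_0^1(\Omega)$ if and only if
$$\mu>\frac{8}{\sqrt3\,\pi\,r(\Omega)},$$
where $r(\Omega):=(4\pi\min R)^{-1}$, computed for $\lambda=0$, is the maximal harmonic radius.
\end{theorem}

\noindent Let us comment on the scope of this result. The equivalence fails on annuli, and for $s>0$ it fails when $x_0$ is close to the boundary (see Section 4.5). Positivity is essential too: for $s=\mu=0$, Sun, Wei and Yang \cite{SWY} found sign-changing solutions in the ball for all $\lambda>0$. For $\lambda_0<\lambda<\lambda_1$ we only prove that \eqref{cond} is sufficient. In particular, we do not determine the full range of solvability in $\lambda$ for $\mu=0$ on a general convex domain.

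\medskip\noindent The main tool is an inequality saying that every supersolution is dominated by the Euclidean extremal. For $n\geq3$, $s\in[0,2)$ and $q=\frac{2(n-s)}{n-2}$, let $K(n,s)$ be the best constant in $(\int_{\R^n}|X|^{-s}|v|^q)^{2/q}\leq K\int_{\R^n}|\nabla v|^2$. By Lieb \cite{Lieb}, it is achieved by the multiples and dilates of
$$U(X):=\big((n-2)(n-s)\big)^{\frac1{q-2}}\big(1+|X|^{2-s}\big)^{-\frac{n-2}{2-s}},$$
which solves $-\Delta U=|X|^{-s}U^{q-1}$.

\begin{theorem}\label{th2}
Let $(M,g)$ be a compact connected Riemannian manifold of dimension $n\geq3$, with or without boundary. Let $a\in C^0(M)$, $x_0\in M$, $s\in[0,2)$ and $\varrho:=d_g(\cdot,x_0)^{-s}$. Assume that $K>0$ satisfies
\begin{equation}\label{HS}
\Big(\int_M\varrho|v|^q\Big)^{2/q}\leq K\,Q(v),\qquad Q(v):=\int_M(|\nabla v|^2+av^2),
\end{equation}
for all $v\in H_0^1(M)$, and let $G$ be the Green's function of $L:=-\Delta_g+a$. Let $u\in H_0^1(M)\cap C^0(M)$ be positive in the interior, with $Lu\in L^{\frac{2n}{n+2}}(M)$ and $Lu\geq\varrho u^{q-1}$. Then, for $1<\alpha<q/2$ and every interior point $z$,
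\begin{equation}\label{key}
\int_M\varrho\,G_z^\alpha\,u^{q-\alpha}\leq\Big(\frac K{K(n,s)}\Big)^{\frac{(\alpha-1)q}{q-2}}\,\frac{\int_{\R^n}|X|^{-s}U^{q-\alpha}}{\big(\int_{\R^n}|X|^{-s}U^{q-1}\big)^\alpha}\;u(z)^\alpha .
\end{equation}
\end{theorem}

\noindent By stereographic projection, equality holds for the constant solution of the Yamabe equation on the round sphere. Turning a Sobolev inequality into a differential inequality along a family of model extremals is an idea of Bakry-Ledoux \cite{BaL} and Ledoux \cite{Led}, whose test-functions depend on the distance. Ours depend on $u$ and $G_z$.

\medskip\noindent To use \eqref{key} in the Pohozaev identity, we need $R$ to increase along the rays issued from its minimum point.

\begin{theorem}\label{th3}
Let $\Omega\subset\R^3$ be a bounded convex domain and $\lambda\leq\lambda_1/4$. Then $R\geq0$, $R\to+\infty$ at $\partial\Omega$, and the restriction of $R$ to any chord of $\Omega$ has exactly one critical point. In particular, $R$ has a unique minimum point $x_0$, and $(x-x_0)\cdot\nabla R(x)\geq0$ in $\Omega$.
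\end{theorem}

\noindent For $\lambda=0$, the convexity of $R$ is due to Cardaliaguet and Tahraoui \cite{CT}; see Liang-Wang \cite{LW} for spectral powers of the Laplacian. The difficult case here is $\lambda>0$. Our use of Gaussian concavity jointly in $(\sqrt t,x)$ follows Borell \cite{Bor}. The bound $R\geq0$, for which we include a short argument, corresponds to the lower bound in a conjecture of Wang recalled in \cite{AdP}.

\medskip\noindent Section 1 contains the proof of Theorem \ref{th2}. The sufficiency of \eqref{cond} is established in Section 2, and Theorem \ref{th3} in Section 3. In Section 4 we derive a sharp Pohozaev inequality, deduce Theorem \ref{th1} and give examples.

\section{A sharp inequality for supersolutions}

We prove Theorem \ref{th2}. Set $m:=(q-2)/2$, which is $2-s$ when $n=3$, and let $f:=Lu$ and $f_0:=\varrho u^{q-1}$. Fix a smooth function $k\geq0$, $k\not\equiv0$, compactly supported in the interior. Let $h:=Gk>0$ be the solution of $Lh=k$ in $H^1_0(M)$, and define
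$$w:=\frac uh,\qquad v_t:=\big(u^{-m}+t^mh^{-m}\big)^{-1/m},\qquad\Psi(y):=\int_0^y(1+r^m)^{-q/m}dr .$$

\medskip\noindent{\bf Step 1:} We claim that, for all $t>0$,
\begin{equation}\label{energy}
Q(v_t)\leq\frac1t\int_Mhf\,\Psi(tw).
\end{equation}
Write $v_t=h\Lambda(w)$ with $\Lambda(w):=w(1+t^mw^m)^{-1/m}$, and let $\Xi(w):=\Psi(tw)/t$. Since $q=2m+2$,
\begin{equation}\label{alg}
\Lambda'^2=\Xi'\quad\hbox{and}\quad\Lambda^q=w^q\,\Xi'.
\end{equation}
Let $\xi_1:=h\,\Xi(w)$ and $\xi_2:=h\,(\Lambda(w)^2-w\,\Xi(w))$. By \eqref{alg} and the Cauchy-Schwarz inequality, $\xi_2\leq0$. The functions $v_t,\xi_1,\xi_2$ are $1$-homogeneous in $(u,h)$ with bounded partial derivatives, so they belong to $H_0^1(M)$. Substituting $\nabla u=w\nabla h+h\nabla w$, we find
$$|\nabla v_t|^2=\nabla u\cdot\nabla\xi_1+\nabla h\cdot\nabla\xi_2,\qquad v_t^2=u\xi_1+h\xi_2 .$$
Hence $Q(v_t)=\int f\xi_1+\int k\xi_2\leq\int f\xi_1$, which is \eqref{energy}.

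\medskip\noindent{\bf Step 2: A differential inequality.} Define
$$Z(t):=\int_Mhf_0\,\Psi(tw)+\Psi(\infty)\int_Mh(f-f_0).$$
Then $Z>0$ increases to $Z_\infty:=\Psi(\infty)\int hf$. By \eqref{alg}, $Z'(t)=\int\varrho\,v_t^q$. Since $f\geq f_0$, \eqref{energy} gives $Q(v_t)\leq Z(t)/t$. It follows from \eqref{HS} that
$$Z'(t)\leq\big(KZ(t)/t\big)^{m+1}.$$
Integrating from $t$ to $\infty$, we get $Z(t)^{-m}\leq Z_\infty^{-m}+K^{m+1}t^{-m}$, that is
\begin{equation}\label{Z}
Z_\infty-Z(t)\leq Z_\infty\Big(1-\big(1+(t_*/t)^m\big)^{-1/m}\Big),\qquad t_*:=K^{\frac q{q-2}}Z_\infty .
\end{equation}

\medskip\noindent{\bf Step 3: Integration in $t$.} We multiply \eqref{Z} by $t^{\alpha-2}$ and integrate over $(0,\infty)$. By Tonelli's theorem and scaling, the left-hand side gives a positive constant times $\int hf_0w^{1-\alpha}$. The right-hand side gives a constant times $Z_\infty t_*^{\alpha-1}$, and this constant is finite because $0<\alpha-1<m$. Therefore
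\begin{equation}\label{keyh}
\int_M\varrho\,h^\alpha u^{q-\alpha}\leq C(q,\alpha)\,K^{\frac{(\alpha-1)q}{q-2}}\Big(\int_Mhf\Big)^\alpha .
\end{equation}

\medskip\noindent{\bf Step 4: The constant.} We repeat the computation on $\R^n$ with $a=0$, $u=U$, $h=1$ and $K=K(n,s)$. Then $f=f_0$, \eqref{energy} is an equality, and each $v_t$ is a multiple of a dilate of $U$. All the inequalities above are thus equalities, which identifies $C(q,\alpha)$ as the constant required in \eqref{key}. Back on $M$, we let $k\to\delta_z$. Then $\int hf=\int ku\to u(z)$, and \eqref{key} follows from \eqref{keyh} and Fatou's lemma. This proves Theorem \ref{th2}.\qed

\medskip\noindent When $n=3$ and $s<1$, the value $\alpha=2$ is admissible, and
$$A:=\int_{\R^3}\frac{U^{q-1}}{|X|^s}=4\pi(m+1)^{\frac1{2m}},\qquad B:=\int_{\R^3}\frac{U^{q-2}}{|X|^s}=\frac{4\pi^2(m+1)}{m^2\sin(\pi/m)}.$$
Thus $c_s=mA^2/B$. If \eqref{HS} holds with $K=K(3,s)$, then \eqref{key} reads
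\begin{equation}\label{key3}
u^2\geq\frac{c_s}m\,T(\varrho u^{q-2}),\qquad\hbox{where }\ Tb(z):=\int G(z,y)^2\,b(y)\,dy .
\end{equation}

\section{A general existence theorem}

From now on $n=3$, $s\in[0,1)$, $a=-\lambda$ and $\varrho=|x-x_0|^{-s}$. The next result is obtained by the method of \cite{BN,J1,J2}.

\begin{theorem}\label{th4}
Let $\Omega\subset\R^3$ be a bounded convex domain, $\lambda<\lambda_1$, $\mu\geq0$, and let $x_0$ be any point of $\Omega$. If $\mu>c_sR(x_0)$, then \eqref{eq} has a solution.
\end{theorem}

\begin{proof}
Take $x_0=0$, and set $S:=\int_{\R^3}\varrho U^q=K(3,s)^{-q/(q-2)}$ and
$$I(v):=\frac12Q(v)-\frac1q\int_\Omega\varrho\,v_+^q-\frac\mu{q-2}\int_\Omega\varrho\,v_+^{q-2}.$$

\noindent{\bf Step 1:} We claim that $\sup_{t>0}I(tv)<(\frac12-\frac1q)S$ for some $v\geq0$, $v\not\equiv0$. Fix a ball $B_r\Subset\Omega$ centered at $0$. Let $U_\epsilon:=\epsilon^{-1/2}U(\cdot/\epsilon)$, $f_\epsilon:=\varrho U_\epsilon^{q-1}1_{B_r}$ and $v_\epsilon:=Gf_\epsilon>0$. We have $\epsilon^{-1/2}f_\epsilon\rightharpoonup A\delta_0$, and the Newtonian potential of $f_\epsilon$ is $U_\epsilon+o(\sqrt\epsilon)$ uniformly. Hence
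$$v_\epsilon=U_\epsilon-\sqrt\epsilon\,\big(AH(\cdot,0)+o(1)\big)\quad\hbox{uniformly on }B_r.$$
This gives $Q(v_\epsilon)=\int f_\epsilon v_\epsilon=S-\epsilon A^2R(0)+o(\epsilon)$. The convexity of $y\mapsto y^q$ and Fatou's lemma give, respectively,
$$\int\varrho\,v_\epsilon^q\geq S-q\epsilon A^2R(0)+o(\epsilon),\qquad\int\varrho\,v_\epsilon^{q-2}\geq\epsilon B+o(\epsilon).$$
Consequently
$$\sup_{t>0}I(tv_\epsilon)\leq\Big(\frac12-\frac1q\Big)S+\frac{\epsilon B}{2m}\big(c_sR(0)-\mu\big)+o(\epsilon),$$
and the claim follows.

\medskip\noindent{\bf Step 2:} Since $q-2>2$, the mountain pass lemma provides a bounded Palais-Smale sequence $(u_j)$ at a level $c\in(0,(\frac12-\frac1q)S)$. A weak limit $u$ of it is a nonnegative critical point of $I$. If $u=0$, the subcritical terms tend to $0$. Along a subsequence, $\int|\nabla u_j|^2$ and $\int\varrho(u_j)_+^q$ then have a common limit $l$, with $c=(\frac12-\frac1q)l$ and $l^{2/q}\leq K(3,s)l$. This forces $l=0$ or $l\geq S$, a contradiction. So $u\not\equiv0$, and $u>0$ by Green's representation formula.
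\end{proof}

\noindent{\bf Remark:} If $u$ solves \eqref{eq}, then $\varrho u^{q-2}\in L^{3/2}$, by the Hardy-Sobolev inequality with weight $|x-x_0|^{-3s/2}$. By the Brezis-Kato theorem \cite{BK}, $u$ lies in every $L^p$ with $p<\infty$. As $s<1$, it follows that $Lu\in L^p$ for some $p>3$. Hence $u\in C^0(\overline\Omega)$ and $u=0$ on $\partial\Omega$.

\section{The Robin function of a convex domain}

In this section we prove Theorem \ref{th3}. The function $H(x,y)-\frac{1-\cos(\sqrt\lambda|x-y|)}{4\pi|x-y|}$ is annihilated by $L$ in each variable. It is therefore real-analytic on $\Omega\times\Omega$, and so is $R$ on $\Omega$.

Let $p_t$ and $p_t^0$ be the heat kernels of $\Omega$ and $\R^3$. Let $\mathbf b$ be the Brownian bridge of duration $1$ from $0$ to $0$ associated with $\Delta$. We set
$$F(t,x):=(4\pi t)^{3/2}p_t(x,x)=\mathbb P\big(x+\sqrt t\,\mathbf b([0,1])\subset\Omega\big)\in(0,1).$$
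Since $G=\int_0^\infty e^{\lambda t}p_t\,dt$, we have
\begin{equation}\label{RF}
R(x)=\int_0^\infty\big(1-e^{\lambda t}F(t,x)\big)(4\pi t)^{-3/2}dt .
\end{equation}
As $t\to0$, $1-F$ and its derivatives are $O(t^N)$ for all $N$, locally uniformly in $x$. As $t\to\infty$, $e^{\lambda_1t}p_t(x,x)\to\phi_1(x)^2$ uniformly and in $C^2_{loc}$, where $\phi_1$ is the normalized first eigenfunction. So \eqref{RF} may be differentiated twice under the integral sign. Let $d(x):=\mathrm{dist}(x,\partial\Omega)$. Comparison with a supporting half-space gives $F\leq1-e^{-d^2/t}$, and hence $R\to+\infty$ at $\partial\Omega$.

\subsection{The case $\lambda\leq0$}
For each path, $\varsigma(x):=\sup\{\tau\,;\,x+\tau\mathbf b([0,1])\subset\Omega\}$ is a concave function of $x$. By \eqref{RF},
$$R(x)=\frac{\sqrt{-\lambda}}{4\pi}+\frac2{(4\pi)^{3/2}}\,\mathbb E\int_{\varsigma(x)}^\infty e^{\lambda\tau^2}\tau^{-2}d\tau .$$
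The last integral is a convex decreasing function of $\varsigma(x)$. Thus $R$ is positive and convex. It is analytic and blows up at the boundary, so it is strictly convex. This proves Theorem \ref{th3} for $\lambda\leq0$.

In the rest of the section $\lambda>0$. After a dilation, we may assume that $\lambda=1$ and $\lambda_1\geq4$.

\subsection{The sign of $R$}
Suppose that $R$ is negative at some point, say $R(0)<0$. Extend $g:=4\pi G_0$ by zero, and define $b(r)\geq0$ by $4\pi b(r)^2=\int_{|x|=r}g^2$. Then $b(0)=1$ and $b'(0)=-4\pi R(0)>0$. In the sense of distributions, $\frac12\Delta g^2=|\nabla g|^2-g^2$ on $\R^3\setminus\{0\}$. Averaging over spheres and using the Cauchy-Schwarz inequality, we get $b''+b\geq0$ where $b>0$. So $b'\cos r+b\sin r$ stays positive, and $b/\cos r$ is strictly increasing on $[0,\pi/2)$.

As in the work of Ashbaugh and Benguria \cite{AB}, we test $\lambda_1$ with $g\psi$ for a radial function $\psi$. With $\psi(r):=\sin\min\{r,\pi/2\}$, this gives
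$$(\lambda_1-1)\int_0^\infty b^2\psi^2dr\leq\int_0^\infty b^2\psi'^2dr .$$
Now $3\psi^2-\psi'^2$ is negative before $\pi/6$ and positive after, and its integral against $\cos^2r$ over $(0,\pi/2)$ is zero. Hence $\int b^2(3\psi^2-\psi'^2)>0$ and $\lambda_1<4$, a contradiction. So $R\geq0$.

\subsection{Two lemmas}
We write $D:=t\partial_t$ and
$$E:=1-F,\qquad\eta:=-\frac{DF}F,\qquad\ell:=-\frac{\log(1-F)}F=1+\frac F2+\frac{F^2}3+\frac{F^3}4+\cdots$$

\begin{lemma}\label{lem1}
We have $\eta\geq4t-\frac32$ and $\eta\geq E\ell$.
\end{lemma}

\begin{proof}
The first bound holds because $e^{\lambda_1t}p_t(x,x)$ is nonincreasing in $t$. The second one says that $t\log(1-F)$ is nondecreasing in $t$, so by exhaustion we may assume that $\Omega$ is smooth.

Take $x=0$, $p^0:=p^0_t(0,y)$ and $h(t,y):=1-p_t(0,y)/p^0\in(0,1]$. The caloric function $p^0h$ is smooth on $[0,\infty)\times\overline\Omega$ and vanishes to infinite order at $t=0$. With $\mathcal L:=\partial_t-\Delta+t^{-1}y\cdot\nabla$, we have $(\partial_t-\Delta)(p^0v)=p^0\mathcal Lv$ for every $v$. In particular $\mathcal Lh=0$, and $t\partial_i$ preserves the kernel of $\mathcal L$.

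We first prove an inequality of Li-Yau type \cite{LY}. For $\xi\in\R^3$, let
$$Y:=4t^2\Delta h+4t\,\xi\cdot\nabla h+|\xi|^2h .$$
Then $p^0Y$ is caloric and vanishes at $t=0$. Let $y\in\partial\Omega$, with outer normal $\nu$ and $\delta:=y\cdot\nu$. Comparison with the supporting half-space gives $h(t,z)\geq e^{-\delta(\delta-z\cdot\nu)/t}$, and both sides equal $1$ at $z=y$. So $0\leq\partial_\nu h\leq\delta/t$ at $y$. Since $\partial_th=0$ there, $\Delta h=t^{-1}\delta\,\partial_\nu h\geq|\nabla h|^2$, and $Y\geq|2t\nabla h+\xi|^2\geq0$. By the maximum principle, $Y\geq0$ everywhere. Minimizing in $\xi$ gives $h\Delta h\geq|\nabla h|^2$.

Now let $X:=Dh+h\log h$. Then $\mathcal LX=\Delta h-|\nabla h|^2/h\geq0$ and $X=0$ on $\partial\Omega$. Since $|h\log h|\leq\sqrt h$, we also have $p^0X\to0$ uniformly as $t\to0$. Hence $X\geq0$. At $y=0$ this is $\eta\geq E\ell$.
\end{proof}

Let $\Phi$ be the standard normal distribution function and $\varphi:=\Phi'$. We set
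$$\chi:=\Phi^{-1}(F),\qquad\gamma:=2+\frac{\chi F}{\varphi(\chi)} .$$

\begin{lemma}\label{lem2}
We have $\gamma\geq1$ and $(\gamma E)^{-1}\leq1+F^2/3$.
\end{lemma}

\begin{proof}
Let $h_c(y):=y\Phi(1-\Phi)-c\varphi(2\Phi-1)$ for $y\geq0$. It vanishes at $0$ and at $\infty$. From $2\Phi-1=2\varphi\sum_{j\geq0}y^{2j+1}/(2j+1)!!$ we obtain
$$h_c''=2\varphi^2\Big((4c-3)y+\sum_{j\geq1}\frac{2j(1-c)-1}{(2j+1)!!}\,y^{2j+1}\Big).$$
For $c=1$ and $c=\frac34$, the coefficients change sign exactly once. So $h_1$ is convex and then concave, whence $h_1\leq0$. Likewise $h_{3/4}$ is concave and then convex, whence $h_{3/4}\geq0$.

If $F\leq\frac12$, then $h_1(-\chi)\leq0$ gives $\gamma E\geq1$. If $F\geq\frac12$, then $\gamma\geq2$, and $h_{3/4}(\chi)\geq0$ gives $\gamma E\geq(5-2F)/4$. We conclude because $(5-2F)(3+F^2)-12=(1-F)(3-3F+2F^2)\geq0$.
\end{proof}

\subsection{The second derivative along a chord}
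The following proposition completes the proof of Theorem \ref{th3}. Subscripts $e$ denote derivatives in the direction $e$.

\begin{proposition}\label{prop1}
Let $x\in\Omega$ and $|e|=1$. If $R_e(x)=0$, then $R_{ee}(x)>0$.
\end{proposition}

\begin{proof}
\noindent{\bf Step 1:} We claim that, for all $t>0$ and $\beta\in\R$,
\begin{equation}\label{ehr}
F_{ee}+4\beta DF_e+4\beta^2D^2F+2\beta F_e+2\beta^2DF\leq(2-\gamma)\frac{(F_e+2\beta DF)^2}F .
\end{equation}
Ehrhard's inequality (\cite{Ehr}, \cite[Section 4.2]{Bog}) states that, for a Gaussian measure $\mathbb P$ on a separable Banach space, $\Phi^{-1}\circ\mathbb P$ is concave under Minkowski combinations of open convex sets. So $(w,y)\mapsto\Phi^{-1}(\mathbb P(\mathbf b([0,1])\subset w\Omega-y))$ is concave. Its perspective $(\tau,x)\mapsto\tau\chi(\tau^2,x)$ is then concave as well. Differentiating twice along $\epsilon\mapsto(\sqrt t(1+\beta\epsilon),x+\epsilon e)$, we get
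$$(\partial_e+2\beta D)^2\chi+2\beta\chi_e+2\beta^2D\chi\leq0 .$$
Since $\chi=\Phi^{-1}(F)$, this is \eqref{ehr}.

\medskip\noindent{\bf Step 2: Choice of $\beta$.} From now on $x$ is fixed. For $\sigma\in\{0,\frac12\}$, we define $\beta(t)$ and $V(t)$ by
$$e^tt^{\sigma-1}F\beta=\frac12\int_t^\infty e^\tau\tau^{\sigma-2}F_e(\tau)\,d\tau,\qquad V:=D\beta+(t+\sigma-1)\beta .$$
Then $F_e+2\beta DF=-2FV$. With $N:=2\beta FV+\beta^2DF$, inequality \eqref{ehr} becomes
$$-\tfrac14F_{ee}\geq-DN-\tfrac12N+2FVD\beta-(2-\gamma)FV^2 .$$
We multiply by $\omega:=e^tt^{-1/2}$, which satisfies $D\omega=(t-\frac12)\omega$, and obtain
$$-\tfrac14\omega F_{ee}\geq-D(\omega N)+\omega F\big(\gamma V^2-2\sigma\beta V+(1-t)\eta\beta^2\big).$$
For a locally Lipschitz function $k(t)$, completing the square in $V$ gives
\begin{equation}\label{lyap}
-\tfrac14\omega F_{ee}\geq D(\omega Fk\beta^2-\omega N)+\omega F\,\mathcal R\,\beta^2,
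\end{equation}
where
$$\mathcal R:=(1-t+k)\eta+\Big(t-\frac32+2\sigma\Big)k-Dk-\frac{(k+\sigma)^2}\gamma .$$

\medskip\noindent{\bf Step 3: Choice of $\sigma$ and $k$.} We take $k=t-\frac12+j$ for $t>\frac12$, and we make the remaining choices according to the value of $F(\frac12)$:
$$\begin{array}{c|c|c|c}
&\sigma&k\ \hbox{ for }t<\frac12&j\\[2pt]\hline
\rule{0pt}{13pt}F(\frac12)\geq\frac14&\frac12&E^{-1}-\frac12&4/(20t-5)\\[4pt]
F(\frac12)<\frac14&0&\frac35\min\{E,\frac34\}^2&1/(10t-2)
\end{array}$$
In both cases $k$ jumps downwards at $t=\frac12$, since $\frac56>\frac45$ and $\frac{27}{80}>\frac13$. We claim that $\mathcal R\geq0$ a.e. on $(0,\frac12)$ and $\mathcal R>0$ on $(\frac12,\infty)$. We use Lemmas \ref{lem1} and \ref{lem2}, together with $DE=F\eta$.

\smallskip\noindent{\bf Case 3.1:} $t>\frac12$. From $\eta\geq4t-\frac32$ and $\gamma\geq1$ we get
$$\mathcal R\geq(3t-2)j-j^2-Dj-\tfrac14-\sigma^2 .$$
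For $\sigma=\frac12$ and $\sigma=0$, the right-hand side equals, respectively,
$$\frac{80t^2-80t+23}{2(20t-5)^2}>0\qquad\hbox{and}\qquad\frac{5t^2-6t+2}{(10t-2)^2}>0 .$$

\smallskip\noindent{\bf Case 3.2:} $t<\frac12$ and $\sigma=\frac12$. Here
$$\mathcal R=(\tfrac12-t+E^{-2})\eta-(\tfrac12-t)(E^{-1}-\tfrac12)-(\gamma E^2)^{-1}.$$
Using $\eta\geq E\ell$ and $\ell\geq1$, we get
$$E\,\mathcal R\geq\ell-(\gamma E)^{-1}-(\tfrac12-t)\big(F+E(\tfrac12-E)\big).$$
By Lemma \ref{lem2}, $\ell-(\gamma E)^{-1}\geq F/2+F^3/4$. Moreover $E(\frac12-E)\leq F^3/2$: the left-hand side is negative when $F<\frac12$, and it never exceeds $\frac1{16}$. Hence $\mathcal R\geq0$.

\smallskip\noindent{\bf Case 3.3:} $t<\frac12$ and $\sigma=0$. Since $\eta\geq E\geq k$ and $\gamma\geq1$,
$$\mathcal R\geq(\tfrac12+k)\eta-Dk-k-k^2 .$$
If $E>\frac34$, then $k=\frac{27}{80}$ and $\mathcal R\geq\frac34(\frac12+k)-k-k^2>0$. If $E<\frac34$, then
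$$(\tfrac12+k)\eta-Dk=\big(\tfrac12+\tfrac35E(3E-2)\big)\eta,$$
and the factor of $\eta$ is positive. In this range $\ell\geq\frac98$ and $k\leq\frac9{20}E$, so
$$\mathcal R/E\geq\tfrac{351}{200}E^2-\tfrac{39}{20}E+\tfrac9{16}>0,$$
the discriminant being negative. This proves the claim.

\medskip\noindent{\bf Step 4:} We claim that $\omega N$ and $\omega Fk\beta^2$ tend to $0$ as $t\to0$ and as $t\to\infty$. At infinity, $F_e=O(F)$, the functions $\beta,V,\eta,k$ grow at most polynomially, and $\omega F$ decays exponentially. At $0$, if $\sigma=0$, then $\beta=O(t)$, while $V,\eta$ and $k$ are bounded.

If $\sigma=\frac12$, the hypothesis $R_e(x)=0$ and \eqref{RF} allow us to replace $\int_t^\infty$ by $-\int_0^t$ in the definition of $\beta$. The inclusion $\Omega-x\pm\epsilon e\subset(1+\epsilon/d(x))(\Omega-x)$ gives $|F_e|\leq2|DF|/d(x)$. By the Cauchy-Schwarz inequality, for small $t$,
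$$\beta^2\leq Ct\Big(\int_0^t\tau^{-1/2}|\partial_\tau F|\,d\tau\Big)^2\leq CtE\int_0^t\tau^{-1}|\partial_\tau F|\,d\tau .$$
So $\beta$ and $k\beta^2$ vanish to infinite order at $0$, while $V$ and $\eta$ are bounded. The claim follows.

\medskip\noindent{\bf Step 5: Conclusion.} We integrate \eqref{lyap} against $dt/t$ on $(0,\frac12)$ and on $(\frac12,\infty)$. The jump of $k$ has the favorable sign, so by \eqref{RF}
$$\tfrac14(4\pi)^{3/2}R_{ee}(x)\geq\int_0^\infty\omega F\,\mathcal R\,\beta^2\,\frac{dt}t\geq0 .$$
Suppose that $R_{ee}(x)=0$. Then for $t>\frac12$ we have $\beta=0$, and \eqref{lyap} is an equality. Hence $F_e=F_{ee}=0$ for $t>\frac12$, and letting $t\to\infty$ gives $(\log\phi_1)_{ee}(x)=0$.

This is impossible. Indeed, $v:=-\log\phi_1$ is convex \cite{BL} and solves $\Delta v=\lambda_1+|\nabla v|^2$, so its Hessian has constant rank by the theorem of Korevaar and Lewis \cite{KL}. The rank is $3$ at a minimum point of $v-|\cdot|^2$.
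\end{proof}

\section{A sharp Pohozaev inequality}

\begin{theorem}\label{th5}
Let $\Omega\subset\R^3$ be a bounded convex domain and $\lambda\leq\lambda_0$. Assume that $x_0=0$ is the minimum point of $R$. Let $u\in H_0^1(\Omega)$ be positive, with $Lu\in L^p(\Omega)$ for some $p>3$ and $Lu\geq\varrho u^{q-1}$. Then
\begin{equation}\label{poh}
P(u):=-\int_\Omega(u+2x\cdot\nabla u)\,Lu\ \geq\ \frac{c_s}m\,R(0)\int_\Omega\varrho\,u^{q-2}.
\end{equation}
\end{theorem}

\subsection{Reduction to smooth domains}
Let $\Omega_j\Subset\Omega$ be smooth convex domains that contain $0$ and increase to $\Omega$. Let $u_j\in H_0^1(\Omega_j)$ solve $Lu_j=Lu$. Then $0<u_j\leq u$, so $Lu_j\geq\varrho u_j^{q-1}$, and $u_j\to u$ in $H_0^1(\Omega)$. By \eqref{RF}, the Robin functions $R_j$ decrease to $R$. Their minimum points $x_j$ satisfy $R(x_j)\leq R_j(x_j)\leq R_j(0)\to R(0)$, so $x_j\to0$ by Theorem \ref{th3}.

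It therefore suffices to prove \eqref{poh} on $\Omega_j$, with the origin moved to $x_j$. The position of the singularity of $\varrho$ plays no role in this proof. We drop the index $j$. Thus, in Sections 4.1 to 4.3, $\Omega$ is smooth, $u\in W^{2,p}(\Omega)$ and $\lambda<\lambda_1(\Omega-\Omega)$.

For $v_1,v_2\in H^2\cap H_0^1$, the Rellich-Pohozaev identity reads
\begin{align*}
\B(v_1,v_2)&:=\int_{\partial\Omega}(x\cdot\nu)\,\partial_\nu v_1\,\partial_\nu v_2-2\lambda\int_\Omega v_1v_2\\
&=-\frac12\int_\Omega\big[(v_1+2x\cdot\nabla v_1)Lv_2+(v_2+2x\cdot\nabla v_2)Lv_1\big].
\end{align*}
In particular $P(u)=\B(u,u)$. The operator $1+x\cdot\nabla_x+y\cdot\nabla_y$ annihilates $|x-y|^{-1}$. It maps $H$ to a continuous function, by the expansion given at the start of Section 3. Letting $Lv_1\to\delta_x$ and $Lv_2\to\delta_y$, we obtain
\begin{equation}\label{BG}
\B(G_x,G_y)=(1+x\cdot\nabla_x+y\cdot\nabla_y)H(x,y).
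\end{equation}
On the diagonal this is a classical identity (compare \cite{BP}). Together with Theorem \ref{th3}, it gives
\begin{equation}\label{diag}
\B(G_z,G_z)=R(z)+z\cdot\nabla R(z)\geq R(0)\geq0\quad\hbox{for all }z\in\Omega .
\end{equation}

\subsection{The case $\lambda\leq0$}
Here \eqref{HS} holds with $K=K(3,s)$, so \eqref{key3} applies. We divide it by $d(z)^2$ and let $z$ tend to $\xi\in\partial\Omega$ along the normal. Fatou's lemma gives
$$(\partial_\nu u(\xi))^2\geq\frac{c_s}m\int_\Omega(\partial_\nu G_y(\xi))^2\,\varrho u^{q-2}(y)\,dy .$$
Both $x\cdot\nu$ and $-2\lambda$ are nonnegative. Integrating this inequality and \eqref{key3} against them, we get
$$\B(u,u)\geq\frac{c_s}m\int_\Omega\B(G_y,G_y)\,\varrho u^{q-2}(y)\,dy .$$
With \eqref{diag}, this proves \eqref{poh}.

\subsection{The case $\lambda>0$}
The two terms of $\B$ now have opposite signs, and we need a maximum principle for such forms. It is a dual version of the fact that the square of a Green's function is again a Green's function. That fact is due to Dellacherie, Mart\'inez and San Mart\'in \cite{DMS} (see also Eisenbaum \cite{Eis}), and our proof adapts the convexity argument they use for matrices.

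\begin{lemma}\label{lem3}
Let $\A(v_1,v_2):=\int_\Omega b\,v_1v_2+\int_{\partial\Omega}\beta\,\partial_\nu v_1\partial_\nu v_2$, where $b\in C^\infty(\overline\Omega)$, $\beta\in C^\infty(\partial\Omega)$ and $\beta\geq0$. Assume that $\A(G_z,G_z)\geq0$ for all $z\in\Omega$. Then $\A(G_x,G_y)\geq0$ for all $x,y\in\Omega$, and $\A(Gf,Gf)\geq0$ for all nonnegative $f\in L^2(\Omega)$.
\end{lemma}

\begin{proof}
By approximation, we may assume that $\beta>0$, and it suffices to show that $\phi(y):=\A(v,G_y)$ is nonnegative when $v=Gf$ with $f\in C_c^\infty(\Omega)$, $f\geq0$, $f\not\equiv0$. By Green's formula, $L\phi=bv$ in $\Omega$ and $\phi=-\beta\partial_\nu v$ on $\partial\Omega$. These boundary values are positive by Hopf's lemma.

If $\phi$ is negative somewhere, then $\phi/v$ attains a negative minimum $-c$ at some $z\in\Omega$. The function $w:=\phi+cv\geq0$ vanishes to second order at $z$. Let $\psi:=G_z^2/v$. It is smooth on $\overline\Omega\setminus\{z\}$, and
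$$L\psi=-(G_z/v)^2f-2v\,|\nabla(G_z/v)|^2\leq0 .$$
On $\partial\Omega$ we have $\psi=0$ and $w\,\partial_\nu\psi=-\beta(\partial_\nu G_z)^2$. We apply Green's identity to $\psi$ and $w$ on $\Omega\setminus B_\epsilon(z)$. The terms on $\partial B_\epsilon(z)$ are $O(\epsilon)$, so
$$\int_\Omega bG_z^2+c\int_\Omega\psi f-\int_\Omega wL\psi=-\int_{\partial\Omega}\beta(\partial_\nu G_z)^2 .$$
Hence $\A(G_z,G_z)<0$, a contradiction.
\end{proof}

\noindent{\bf Step 1:} We claim that \eqref{key3} holds. By \eqref{diag}, Lemma \ref{lem3} and \eqref{BG}, the function $\tau\mapsto\tau H(\tau x,\tau y)$ is nondecreasing on $(0,1]$. It tends to $0$ with $\tau$, so $H\geq0$. For $v\in C_c^\infty(\Omega)$ and $f:=\varrho|v|^{q-1}$, it follows that
$$\Big(\int\varrho|v|^q\Big)^2\leq Q(v)\int f\,Gf\leq Q(v)\iint\frac{f(x)f(y)}{4\pi|x-y|}\leq K(3,s)\,Q(v)\Big(\int\varrho|v|^q\Big)^{2-\frac2q}.$$
The last step is the dual form of the Euclidean Hardy-Sobolev inequality. So \eqref{HS} holds with $K=K(3,s)$, and the claim follows.

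\medskip\noindent{\bf Step 2:} We claim that $\int_\Omega b\geq0$ whenever $b\in C^\infty(\overline\Omega)$ and $Tb\geq0$. By Lemma \ref{lem3}, $\int bG_xG_y\geq0$ for all $x,y$. Let $\Pi_\xi(y):=-\partial_\nu G_y(\xi)$ be the Poisson kernel. We divide by $d(x)d(y)$ and let $x,y$ tend to distinct points $\xi,\xi'\in\partial\Omega$. The standard bound $G(x,z)\leq Cd(x)|x-z|^{-2}$ gives uniform integrability, so $\int b\,\Pi_\xi\Pi_{\xi'}\geq0$.

Since $\lambda<\lambda_1(\Omega-\Omega)$, a dilate $\theta$ of the first eigenfunction of $\Omega-\Omega$ is positive and satisfies $L\theta=0$ near $\overline\Omega-\overline\Omega$. We normalize it by $\theta(0)=1$. We apply Poisson's formula to $\theta(y-y')$ in each variable, and then take $y'=y$. This gives
$$1=\iint_{\partial\Omega\times\partial\Omega}\theta(\xi-\xi')\,\Pi_\xi(y)\Pi_{\xi'}(y)\,d\xi\,d\xi'\quad\hbox{for all }y\in\Omega .$$
Integrating against $b$ proves the claim.

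\medskip\noindent{\bf Step 3:} We claim that there is a nonnegative Radon measure $\mathfrak m$ on $\Omega$ such that $T\mathfrak m=1$ a.e. and $T\mathfrak m\leq1$ everywhere. By Step 2, $Tb\mapsto\int b$ is a well-defined positive functional. By M. Riesz's extension theorem, it extends to a positive functional $J$ on the space of continuous functions on $\Omega$ that are bounded in absolute value by a multiple of $T1$. Let $\mathfrak m$ be the measure representing $J$ on $C_c(\Omega)$.

Let $b\in C_c^\infty(\Omega)$ be nonnegative. Then $Tb=O(d^2)$, whereas $T1\geq d/(12\pi)$ by comparison with the Green's function of $-\Delta$ in a ball. So $(Tb-\epsilon T1)_+$ has compact support, and
$$0\leq J(Tb)-J\big((Tb-\epsilon T1)_+\big)\leq\epsilon|\Omega| .$$
Letting $\epsilon\to0$ gives $\int Tb\,d\mathfrak m=\int b$. Hence $T\mathfrak m=1$ a.e. By lower semicontinuity, $T\mathfrak m\leq1$ everywhere.

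\medskip\noindent{\bf Step 4:} We claim that $\B(u,u)\geq R(0)\int u^2d\mathfrak m$. Fix $\epsilon>0$, a compact set $\Sigma\subset\Omega$ and a compact neighborhood $\Sigma'\subset\Omega$ of $\Sigma$. Let $b_\delta\in C_c^\infty(\Omega)$ be the mollification of $1_\Sigma\mathfrak m$ at scale $\delta$. For $\delta$ small, $y\in\Sigma$ and $|\zeta|\leq\delta$, we have
$$G(x,y+\zeta)^2\leq(1+\epsilon)\times\begin{cases}G(x-\zeta,y)^2&\hbox{if }x\in\Sigma',\\ G(x,y)^2&\hbox{if }x\notin\Sigma'.\end{cases}$$
The first bound holds because $|x-y|G(x,y)$ is continuous and positive. The second follows from the interior gradient estimate for positive solutions. By Step 3, $Tb_\delta\leq1+\epsilon$. In view of \eqref{diag}, Lemma \ref{lem3} applies to
$$\A(v_1,v_2):=\B(v_1,v_2)-\frac{R(0)}{1+\epsilon}\int_\Omega b_\delta\,v_1v_2$$
and gives $\A(u,u)\geq0$. We let $\delta\to0$, then $\epsilon\to0$ and $\Sigma\uparrow\Omega$, and the claim follows.

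\medskip\noindent Combining Steps 4, 1 and 3, we obtain
$$P(u)\geq R(0)\int u^2\,d\mathfrak m\geq\frac{c_s}mR(0)\int T(\varrho u^{q-2})\,d\mathfrak m=\frac{c_s}mR(0)\int_\Omega\varrho\,u^{q-2}.$$
This proves Theorem \ref{th5}.\qed

\subsection{Proof of Theorem \ref{th1}}
The minimum point of $R$ is unique by Theorem \ref{th3}, and \eqref{cond} is sufficient by Theorem \ref{th4}. Conversely, take $x_0=0$ and let $u$ solve \eqref{eq}. Since $\mathrm{div}(\varrho x)=\frac q2\varrho$, an integration by parts gives
$$P(u)=\mu\Big(\frac q{q-2}-1\Big)\int_\Omega\varrho\,u^{q-2}=\frac\mu m\int_\Omega\varrho\,u^{q-2}.$$
By the remark in Section 2, Theorem \ref{th5} applies to $u$. Hence $\mu\geq c_sR(0)$.

It remains to exclude $\mu=c_sR(0)$. Assume this equality, and let $v\in C_c^\infty(\Omega\setminus\{0\})$. For $|\epsilon|$ small, Theorem \ref{th5} applies to $u+\epsilon v$ if $\mu>0$, and to $\frac12(u+\epsilon v)$ if $\mu=0$. In both cases
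$$P(u+\epsilon v)-\frac\mu m\int_\Omega\varrho\,(u+\epsilon v)^{q-2}\geq0,$$
with equality at $\epsilon=0$. As $v$ has compact support, the derivative of $P(u+\epsilon v)$ at $\epsilon=0$ is $-4\lambda\int uv$. Since $v$ is arbitrary, we get $2\lambda+\mu\varrho u^{q-4}=0$ in $\Omega\setminus\{0\}$. Now $q>4$ and $u=0$ on $\partial\Omega$, so $\lambda=0$, and then $\mu=0$ and $R(0)=0$. But $R>0$ when $\lambda=0$. This contradiction proves \eqref{cond}. The last assertion of the theorem follows from $c_0=32/\sqrt3$.\qed

\subsection{Examples}
\noindent{\it The ball.} In the unit ball, $\lambda_0=\pi^2/4$ and $4\pi R(0)=\sqrt\lambda\cot\sqrt\lambda$. The latter is negative for $\pi^2/4<\lambda<\pi^2$. So, for $x_0=0$ and all $\lambda<\pi^2$, $\mu\geq0$ and $s\in[0,1)$, problem \eqref{eq} is solvable if and only if $4\pi\mu>c_s\sqrt\lambda\cot\sqrt\lambda$. For $s=\mu=0$ this is the theorem of Brezis and Nirenberg.

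\smallskip\noindent{\it The cube.} In the unit cube with $\lambda=0$, the minimum point of $R$ is the center. By the method of images, $4\pi\min R$ is the Madelung constant $1.7475\ldots$ So $-\Delta u=u^5+\mu u^3$ has a positive solution exactly when $\mu>2.569\ldots$

\smallskip\noindent{\it The role of the hypotheses.} On an annulus, with $s=\lambda=0$, there is a radial solution for every $\mu\geq0$, although $\min R>0$. On a convex domain, the bound $\varrho\geq(\mathrm{diam}\,\Omega)^{-s}$ shows that the claim of Step 1 in Section 2 holds for all $\mu$ larger than a constant independent of $x_0$. For such $\mu$, \eqref{eq} is solvable for every $x_0$, although $R(x_0)\to+\infty$ at the boundary. So for $s>0$ some restriction on the singular point is needed.

\end{document}
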